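\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sr}{Sr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The stable range of polynomial rings and of finitely generated rings}
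\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a reciprocity law for rows over the Excision ring and use it to
compute Bass's stable range. A finitely generated commutative ring of dimension
$d\geq 3$ has stable range exactly $d$. An affine algebra of dimension $d$ over
an infinite finitely generated field has stable range exactly $d+1$. This
determines the stable range of the polynomial rings over every finitely
generated field. Relative versions hold too. We then construct, for every
$r\geq 2$, non-free stably free modules of rank $r$ on smooth affine varieties
of dimension $r$ over $\CC(s,t)$ and over global and $p$-adic fields, of
dimension $r+1$ over finite fields, and of dimension $r+2$ over algebraically
closed fields.
\end{abstract}

\maketitle

\section{Introduction}

In Topology dimension can be read off from an extension problem. A compact
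space $X$ has dimension less than $n$ exactly when every map from a closed
subspace to $\RR^n\setminus\{0\}$ extends to $X$. The algebraic counterpart of
such a map is a unimodular row of length $n$. The counterpart of dimension is
the stable range $\Sr(R)$ of a commutative ring $R$: the least $n$ such that
unimodular rows of length $n$ lift to $R$ from all its quotients. Vaserstein
\cite{Va} showed that the ring of continuous real functions on $X$ has stable
range $\dim X+1$, and that the ring of continuous complex functions has stable
range $\lfloor \dim X/2\rfloor+1$.

In Algebra the stable range governs the cancellation and stability theorems of
classical $K$-theory. Bass \cite{Ba} proved that $\Sr(R)\leq d+1$ for a
noetherian ring of dimension $d$. The problem of finding the exact value, first
of all for the polynomial ring $k[X_1,\ldots,X_n]$ over a field, has been
studied since the early 1970s. The results known to us are the following.

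\begin{itemize}
\item[1.] The value is $n+1$ if $k\subset\RR$ (Vaserstein \cite{Va}, by
topology), or if the transcendence degree of $k$ is large compared with $n$
(Suslin \cite{Su3}, by means of the Milnor group $K_n^M(k)$).

\item[2.] The value is at most $n$ if $n\geq2$ and $k$ is algebraic over a
finite field. Also $\Sr(\ZZ[X_1,\ldots,X_n])=n+1$ for $n\geq 2$ (Vaserstein and
Suslin \cite{VS}).

\item[3.] Over any field there is a lower bound of about $n/2$ (Gabel
\cite{Ga}). Better bounds can be extracted from the stably free modules of prime
rank found by Mohan Kumar \cite{MK}. For instance they give the bound $n-1$
when $n-3$ is prime.
\end{itemize}

These results do not give the value for general $n$ over finite fields, totally
imaginary number fields or global function fields. Such fields have no real
place, and $K_n^M(k)=0$ for $n\geq3$ (see \cite{BT}).

Whether a row lifts from $R/I$ is a question about the pair $(R,I)$. Gupta,
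Garge and Rao \cite{GGR}, building on Milnor \cite{Mi} and van der Kallen
\cite{vdK}, treat questions about pairs by passing to the Excision ring
$R\oplus I$, whose spectrum consists of two copies of $\Spec R$ glued along
$V(I)$. They also study rows by cutting down to a surface, where the Mennicke
symbol is multiplicative. We state our argument over the same ring and make a similar cut, though we
do not need their theorems. Two lifts of one row make up a single row over
$R\oplus I$. Moving from one sheet to the other sweeps out a curve, and on this
curve we use the tame symbol.

In \S3 we obtain in this way a reciprocity law for the Excision ring (Theorem
\ref{law}). The main point is to choose $I$ so that each point at infinity of the
curve, over which we have no control, contributes a norm from one fixed field
extension. For this we use the iterated norm forms of Artin and Lang \cite{La},
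which Mohan Kumar \cite{MK} brought into the study of projective modules. The
link between Mennicke symbols and reciprocity laws is due to Bass, Milnor and
Serre \cite{BMS}. Zero-cycles on the double have been studied by Binda and
Krishna \cite{BK}.

In \S4 and \S5 we deduce the following (Theorems \ref{fg}, \ref{affine} and
\ref{poly}).

\begin{itemize}
\item[1.] Every finitely generated ring of dimension $d\geq3$ has stable range
$d$.

\item[2.] Every affine algebra of dimension $d$ over an infinite finitely
generated field has stable range $d+1$. Over an arbitrary field the stable range
is at least $d-1$.

\item[3.] For a finitely generated field $k$ and $n\geq2$,
\[
\Sr(k[X_1,\ldots,X_n])=
\begin{cases} n & \text{if $k$ is finite},\\
n+1 & \text{if $k$ is infinite}.\end{cases}
\]
\end{itemize}
For domains the same values hold for every non-zero ideal. We do not settle the
problem for all fields. Over $\overline{\FF}_p$ and $\overline{\QQ}$, for
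example, our bounds leave two and three possible values respectively (see Remark
\ref{left}).

In \S6 the same forms give a by-product on stably free modules over an affine
algebra of dimension $d$. Suppose, for simplicity, that the base field has
characteristic zero. Such modules are free in rank $d$ if the field has
cohomological dimension at most one (Suslin \cite{Su2}). They are free in rank
$d-1$ if the field is algebraically closed and the algebra is smooth (Fasel, Rao
and Swan \cite{FRS}). Mohan Kumar's examples show that freeness can fail in rank
$d-2$ when $d-2$ is prime; see \cite{Ma} for a recent use of his construction.
We show that it can fail in rank $d-2$ for every $d\geq4$. We also show that
Suslin's theorem fails in every dimension $d\geq2$ over $\CC(s,t)$, $\QQ(i)$ and
$\QQ_p$, which have cohomological dimension two. That case is mentioned as
unknown in the introduction of \cite{GGR}.

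\section{Preliminaries}

All rings are commutative with $1$, and dimension means Krull dimension. A
finitely generated ring is a $\ZZ$-algebra of finite type. An affine algebra is
an algebra of finite type over a field. We write $\Um_n(R)$ for the set of rows
in $R^n$ whose entries generate the unit ideal, and $\Um_n(R,I)$ for the subset
of rows congruent to $e_1=(1,0,\ldots,0)$ modulo an ideal $I$. The elementary
subgroup of $\GL_n(R)$ is $\E_n(R)$.

\begin{definition}[Stable range]
A row $(a_1,\ldots,a_n,b)\in\Um_{n+1}(R)$ is \emph{reducible} if
$(a_1+c_1b,\ldots,a_n+c_nb)$ is unimodular for some $c_i\in R$. An ideal $I$
satisfies condition $\Sr_n$ if every row in $\Um_{n+1}(R,I)$ is reducible with
all $c_i\in I$. The least such $n\geq1$ is denoted by $\Sr(I)$. The case $I=R$
defines $\Sr(R)$.
\end{definition}

We recall some results from \cite{Ba} and \cite{Va}.

\begin{lemma}[Bass, Vaserstein]\label{basic}
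Let $I$ be an ideal of a ring $R$.
\begin{enumerate}[(a)]
\item Condition $\Sr_n$ implies condition $\Sr_{n+1}$.
\item $\Sr(I)\leq\Sr(R)$ and $\Sr(R/I)\leq\Sr(R)$.
\item If $R$ is noetherian of dimension $d$, then $\Sr(R)\leq d+1$, and
$\E_n(R)$ is transitive on $\Um_n(R)$ for $n\geq d+2$.
\end{enumerate}
\end{lemma}

Thus one irreducible row in $\Um_{n+1}(R,I)$ gives $\Sr(R)\geq\Sr(I)\geq n+1$.
Our upper bounds come from (\cite{VS}, Corollary 18.1.2 and \S17).

\begin{theorem}[Vaserstein, Suslin]\label{upper}
\
\begin{enumerate}[(a)]
\item If $R$ is a finitely generated ring of dimension $d\geq2$, then
$\E_{d+1}(R)$ is transitive on $\Um_{d+1}(R)$.
\item If $A$ is an affine algebra of dimension $d$ over a subfield of
$\overline{\FF}_p$, then $\Sr(A)\leq\max\{2,d\}$.
\end{enumerate}
\end{theorem}

\begin{definition}[Excision ring]
For an ideal $I$ of $R$, give $R\oplus I$ the product
$(r,i)(s,j)=(rs,rj+si+ij)$. The ring homomorphisms $p_0(r,i)=r$ and
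$p_1(r,i)=r+i$ identify $R\oplus I$ with the double $R\times_{R/I}R$ (see
\cite{GGR}, \S3 and \S4).
\end{definition}

\begin{remark}\label{translate}
Let $x\in R^n$ and suppose $(x,b)$ is unimodular. Then $(x,b)$ is reducible if
and only if there is a row $v\in(R\oplus bR)^n$ with $p_0(v)=x$ and $p_1(v)$
unimodular. Indeed the rows with $p_0(v)=x$ are those with entries $(x_i,c_ib)$.
\end{remark}

\begin{definition}[Iterated norm forms, {\it cf.} \cite{La}, \cite{MK}]
Let $f\in\cO[T]$ be a monic polynomial of degree $M\geq2$ over a ring $\cO$. Put
$q(X,Y)=Y^Mf(X/Y)$ and
\[
F_1=X_1,\qquad F_{j+1}=q\bigl(F_j,\,X_{j+1}^{M^{j-1}}\bigr).
\]
Then $F_j\in\cO[X_1,\ldots,X_j]$ is homogeneous of degree $M^{j-1}$ and monic in
$X_1$. We call the $F_j$ the \emph{forms attached to $f$}.
\end{definition}

\begin{lemma}\label{aniso}
Let $\cO\to E$ be a homomorphism to a field in which $f$ has no root. Then the
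only zero of $F_j$ in $E^j$ is the origin.
\end{lemma}

\begin{proof}
Suppose $q(\xi,\eta)=0$. Then $\eta=0$, since otherwise $\xi/\eta$ is a root of
$f$. Hence $\xi^M=0$. Now use induction on $j$.
\end{proof}

\begin{lemma}\label{norms}
Let $V$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$
and residue field $\kappa$. Let $f\in V[T]$ be monic of degree $M$, and let
$L=K[T]/(f)$.
\begin{enumerate}[(a)]
\item If $f$ is irreducible over $\kappa$, then $L$ is a field, and every element
of $\Nm_{L/K}L^*$ has valuation divisible by $M$.
\item If $f=T^M-\pi$, then $L$ is a field, and every element of
$V^*\cap\Nm_{L/K}L^*$ reduces to an $M$-th power in $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $V'=V[T]/(f)$ is a discrete valuation ring, and units of $V'$ have
norm in $V^*$. In (a), $\pi$ is a uniformizer of $V'$ and has norm $\pi^M$. In
(b), $T$ is a uniformizer and has norm $\pm\pi$. So an element $\eta$ with norm
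in $V^*$ is a unit of $V'$. Its norm modulo $\pi$ is computed in
$\kappa[T]/(T^M)$, and equals $\eta(0)^M$.
\end{proof}

Let $E$ be a function field in one variable over $K$. A place of $E/K$ is a
normalized discrete valuation $w$ of $E$ which is trivial on $K$. Its residue
field is written $K(w)$. For $\phi,\gamma\in E^*$ the tame symbol
$(\phi,\gamma)_w\in K(w)^*$ is the residue of
\[
(-1)^{w(\phi)w(\gamma)}\phi^{w(\gamma)}\gamma^{-w(\phi)}.
\]
It equals $1$ if either $\phi$ or $\gamma$ is a unit at $w$ with residue $1$. The
next result holds over any field $K$ (see \cite{We}, Chapter V, \S6).

\begin{theorem}[Weil reciprocity]\label{weil}
For $\phi,\gamma\in E^*$ one has $\prod_w\Nm_{K(w)/K}(\phi,\gamma)_w=1$.
\end{theorem}

\section{A reciprocity law for the Excision ring}

In this section $K$ is a field, $f\in K[T]$ is monic and irreducible of degree
at least $2$, and $L=K[T]/(f)$. The $F_j$ are the forms attached to $f$.

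\begin{theorem}[Reciprocity law]\label{law}
Let $A$ be an affine domain of dimension $n\geq1$ over $K$, finite over a
subalgebra $K[y_1,\ldots,y_N]$. Let $a,b\in K^*$, and put
\[
\Phi=F_N(y_1,\ldots,y_N),\qquad I=(\Phi+a)(\Phi+b)A.
\]
Suppose there is a row $v\in(A\oplus I)^n$ such that
\begin{enumerate}[(i)]
\item the entries of $p_0(v)$ generate a proper ideal $J$ containing
$y_1,\ldots,y_N$;
\item $p_1(v)$ is unimodular.
\end{enumerate}
Then $(a/b)^e\in\Nm_{L/K}L^*$ for some $e$ with $1\leq e\leq\dim_KA/J$.
\end{theorem}

\begin{proof}
By (i), $A/J$ is finite dimensional and $\Phi\in J$. Write the entries of $v$ as
$(x_i,z_i)$ with $z_i\in I$, and put
\[
\Gamma=A[\lambda]/(x_1+\lambda z_1,\ldots,x_n+\lambda z_n).
\]
Then $\Gamma/\lambda\Gamma=A/J$, and by (ii) $\lambda-1$ is a unit of $\Gamma$.
In $\Gamma/I\Gamma$ the $z_i$ vanish, hence so do the $x_i$ and $\Phi$. There we
get $ab=(\Phi+a)(\Phi+b)=0$, so $\Gamma/I\Gamma$ is the zero ring. Thus
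$\Phi+a$ and $\Phi+b$ are units of $\Gamma$.

We cut down to a curve. Choose a maximal ideal $\mathfrak M$ of $A[\lambda]$
containing $J$ and $\lambda$. Choose a prime $\mathfrak q\subset\mathfrak M$
which is minimal over the $n$ elements $x_i+\lambda z_i$. By Krull's theorem the
domain $C=A[\lambda]/\mathfrak q$ has dimension at least one. It is a quotient
of $\Gamma$, and $C/\lambda C$ is a non-zero quotient of $A/J$. So
$\lambda\neq0$ in $C$, and $\dim C=1$.

Let $E$ be the fraction field of $C$ and $D$ its normalization. Since $D/C$ is
finite dimensional over $K$, we have
\[
e:=\dim_KD/\lambda D=\dim_KC/\lambda C,\qquad 1\leq e\leq\dim_KA/J.
\]
We apply Theorem \ref{weil} to
\[
\phi=\frac{\Phi+a}{\Phi+b},\qquad \gamma=\frac{\lambda}{\lambda-1}.
\]
The places $w$ of $E/K$ are of three kinds.

\smallskip
\emph{Case 1: $w(\lambda)<0$.} Then $\gamma$ has residue $1$, so the symbol is
$1$.

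\smallskip
\emph{Case 2: $w(\lambda)\geq0$ and $w(y_j)\geq0$ for all $j$.} As $D$ is
integral over $K[y_1,\ldots,y_N,\lambda]$, these places are exactly the maximal
ideals of $D$. Both $\phi$ and $\lambda-1$ are units of $D$, so the symbol is
the residue of $\phi^{w(\lambda)}$. If $w(\lambda)>0$, then $J$ maps to zero in
$K(w)$, and $\phi$ has residue $a/b$. Since
$\sum w(\lambda)[K(w):K]=e$, the sum being over these places, they contribute
$(a/b)^e$ in all.

\smallskip
\emph{Case 3: $w(\lambda)\geq0$ and $w(y_j)<0$ for some $j$.} If $f$ has a root
in $K(w)$, then $L$ embeds in $K(w)$, and the contribution of $w$ lies in
$\Nm_{L/K}L^*$. Suppose $f$ has no root in $K(w)$. Choose $j$ with $w(y_j)$
least. The residues of $y_1/y_j,\ldots,y_N/y_j$ are not all zero. By Lemma
\ref{aniso},
\[
\Phi/y_j^{\deg F_N}=F_N(y_1/y_j,\ldots,y_N/y_j)
\]
is a unit at $w$. Hence $w(\Phi)<0$. So $\phi$ has residue $1$ and the symbol
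is $1$.

\smallskip
The product of all the contributions is $1$. Therefore
$(a/b)^e\in\Nm_{L/K}L^*$.
\end{proof}

\begin{corollary}\label{explicit}
Let $a,b\in K^*$, and suppose $a/b$ is not a norm from $L$. Then for every
$n\geq1$ the unimodular row
\[
\bigl(X_1,\ldots,X_n,\,(F_n+a)(F_n+b)\bigr)
\]
over $K[X_1,\ldots,X_n]$ is irreducible.
\end{corollary}

\begin{proof}
Apply Remark \ref{translate} and Theorem \ref{law} with $y_i=X_i$. Here
$\dim_KA/J=1$.
\end{proof}

\begin{remark}
By Lemma \ref{norms}(a), for $K=\QQ(i)$ one may take $f=T^2-2$, $a=2+i$ and
$b=1$. For a second example, let $f$ be an irreducible cubic over $\FF_q$. Then
$(X_1,\ldots,X_n,F_n^2+tF_n+1)$ is irreducible over $\FF_q[t,X_1,\ldots,X_n]$.
To see this put $t=u+u^{-1}$, and take $K=\FF_q(u)$, $a=u$ and $b=u^{-1}$.
\end{remark}

\section{Relative stable range: a lower bound}

We now pass from polynomial rings to arbitrary domains of finite type and to
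their ideals. The row has to be unimodular over the whole ring, but its
irreducibility may be tested on a generic fibre.

\begin{definition}[Admissible base]
Let $\cO$ be a domain with fraction field $K$. We call $\cO$ \emph{admissible}
if there is a non-zero $u$ in an algebraic closure of $K$ such that
$t=u+u^{-1}$ lies in $\cO$ and the following holds. For every $m\geq1$ there is
a monic $f\in\cO[T]$, irreducible over $K'=K(u)$, such that none of
$u^2,u^4,\ldots,u^{2m}$ is a norm from $K'[T]/(f)$ to $K'$.
\end{definition}

Such a $u$ is not a root of unity, so an admissible domain is infinite.

Let us call a field \emph{unbounded} if it is neither algebraically closed nor
real closed. An unbounded field has irreducible polynomials of arbitrarily large
degree. For a perfect field this follows from the Artin--Schreier theorem and
the primitive element theorem. For an imperfect field take $T^{p^i}-c$, where
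$c$ is not a $p$-th power.

\begin{lemma}\label{admissible}
The following domains are admissible.
\begin{enumerate}[(a)]
\item A field with a discrete valuation whose residue field is unbounded.
\item The polynomial ring $k[t]$ over an unbounded field $k$.
\item The polynomial ring $k[s,t]$ over any field $k$.
\item The ring $\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) let $u$ be a uniformizer, and let $f$ be a monic lift of an irreducible
polynomial of degree $M>2m$ over the residue field. In (b) and (c) define $u$ by
$u+u^{-1}=t$. Then $K'$ is $k(u)$ or $k(s,u)$, and we give it the $u$-adic
valuation. In (b) take $f\in k[T]$ irreducible of degree $M>2m$. In (c) take
$f=T^M-s$ with $M>2m$. In these three cases Lemma \ref{norms}(a) applies.

In (d) let $u=(3+\sqrt5)/2$, so that $t=3$. This is a unit of infinite order in
the integers of $K'=\QQ(\sqrt5)$. Choose a prime $\mathfrak l$ of $K'$, lying
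over a rational prime $\ell\neq5$, which divides none of
$u^2-1,\ldots,u^{2m}-1$. Then $\ell$ is a uniformizer at $\mathfrak l$. Put
$M=\ell^2-1$ and $f=T^M-\ell$. By Lemma \ref{norms}(b), a norm which is a unit
at $\mathfrak l$ is congruent to $1$ modulo $\mathfrak l$. So none of
$u^2,\ldots,u^{2m}$ is a norm.
\end{proof}

\begin{theorem}\label{lower}
Let $\cO$ be an admissible domain with fraction field $K$. Let $R\supset\cO$ be
a domain of finite type over $\cO$, and let $n=\dim(R\otimes_{\cO}K)$. Then
$\Sr(I)\geq n+1$ for every non-zero ideal $I$ of $R$.
\end{theorem}

\begin{proof}
We may assume $n\geq1$. Put $A=R\otimes_{\cO}K$.

We first choose $n$ entries of a relative row. The ideal $I$ contains an element
$c_0$ transcendental over $K$. Indeed, if $0\neq c_1\in I$ and $r\in R$ is
transcendental, then one of $c_1$, $c_1r$ is transcendental. The map
$c_0:\Spec A\to\Aff^1_K$ is dominant, so its image omits only finitely many
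points. As $\cO$ is infinite, there is a non-zero $\rho\in\cO$ such that $1/\rho$
lies in the image. Put
\[
c=\rho c_0\in I,\qquad x_1=1-c.
\]
Then $x_1$ is a non-zero non-unit of $A$, and $\dim A/x_1A=n-1$. By Noether
normalization $A/x_1A$ is finite over a polynomial subring generated by the
images of some $z_2,\ldots,z_n\in A$. After clearing denominators we may take
$z_i\in R$. Put $x_i=cz_i\in I$ for $i\geq2$, and let $J=(x_1,\ldots,x_n)R$.
Since $c\equiv1$ modulo $x_1$, we have $J=(x_1,z_2,\ldots,z_n)R$. So
$m=\dim_KA/JA$ is finite, and it is non-zero by lying over.

Next we choose the last entry. Let $r_1,\ldots,r_N$ generate $R$ over $\cO$. As
$A/JA$ is finite dimensional, there are non-constant $P_j\in K[T]$ with
$y_j=P_j(r_j)\in JA$. Multiplying $P_j$ by a non-zero element of $\cO$, we may
assume $y_j\in J$. The algebra $A$ is finite over $K[y_1,\ldots,y_N]$. Take $u$,
$t$ and $f$ as in the definition of admissibility for this $m$. With the form
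$F_N$ attached to $f$, put
\[
\Phi=F_N(y_1,\ldots,y_N)\in J,\qquad G=\Phi^2+t\Phi+1.
\]
We have $cG\equiv1$ modulo $J$. Hence
\[
(x_1,\ldots,x_n,cG)\in\Um_{n+1}(R,I).
\]

Suppose this row is reducible. Let $A'$ be the quotient of $A\otimes_KK'$ by a
prime lying over the zero ideal of $A$. It is an affine domain of dimension $n$
over $K'$, and a finite extension of $A$. So $JA'$ is a proper ideal, and
$\dim_{K'}A'/JA'\leq m$. In $A'$ we have $G=(\Phi+u)(\Phi+u^{-1})$. By Remark
\ref{translate} there is a row $v$ over $A'\oplus GA'$ with
$p_0(v)=(x_1,\ldots,x_n)$ and $p_1(v)$ unimodular. By Theorem \ref{law},
$u^{2e}$ is a norm from $K'[T]/(f)$ for some $e$ with $1\leq e\leq m$. This
contradicts the choice of $f$.
\end{proof}

\section{Stable range of finitely generated rings and affine algebras}

\begin{theorem}\label{fg}
Let $R$ be a finitely generated ring of dimension $d\geq3$. Then $\Sr(R)=d$. If
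$R$ is a domain, then $\Sr(I)=d$ for every non-zero ideal $I$.
\end{theorem}

\begin{proof}
The upper bound is due to Vaserstein and Suslin; we deduce it from Theorem
\ref{upper}(a). Let $(a,b)\in\Um_{d+1}(R)$ with $a\in R^d$. Let $H$ be the ideal
of elements killed by a power of $b$, and put $R'=R/H$. Then $b$ is not a zero
divisor in $R'$, so $\dim R'/bR'\leq d-1$. By Theorem \ref{upper}(a) or Lemma
\ref{basic}(c), the image of $a$ is the first row of a matrix in
$\E_d(R'/bR')$. Lifting this matrix to $\E_d(R')$, we find $c\in R^d$ such that
$a+bc$ is unimodular over $R'$. A prime of $R$ containing the entries of $a+bc$
therefore does not contain $H$. So it contains $b$, and then also the entries of
$a$, which is impossible. Thus $\Sr(R)\leq d$.

By Lemma \ref{basic}(b) it remains to show that $\Sr(I)\geq d$ when $R$ is a
domain and $I\neq0$. In characteristic zero take $\cO=\ZZ$. In characteristic
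$p$ take $\cO=\FF_p[t]$ for a transcendental element $t\in R$. In both cases
$\cO$ is admissible and the generic fibre has dimension $d-1$. Now apply Theorem
\ref{lower}.
\end{proof}

\begin{remark}
The hypothesis $d\geq3$ is needed. In dimension two one has $\Sr(\FF_q[X,Y])=2$,
but $\Sr(\ZZ[X])=3$ (see \cite{GMV}, \cite{Gu}).
\end{remark}

\begin{theorem}\label{affine}
Let $A$ be an affine algebra of dimension $d$ over a field $k$.
\begin{enumerate}[(a)]
\item If $k$ has a discrete valuation with unbounded residue field, then
$\Sr(A)=d+1$. This applies to every infinite finitely generated field.
\item If $k$ is unbounded, then $\Sr(A)\geq d$. Equality holds if $d\geq2$ and
$k$ is a proper subfield of $\overline{\FF}_p$.
\item In all cases $\Sr(A)\geq d-1$.
\end{enumerate}
If $A$ is a domain, the same statements hold for $\Sr(I)$, for every non-zero
ideal $I$.
\end{theorem}

\begin{proof}
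The upper bounds are in Lemma \ref{basic} and Theorem \ref{upper}(b). For the
lower bounds we may assume that $A$ is a domain, and that the asserted bound is
at least $2$. Apply Lemma \ref{admissible} and Theorem \ref{lower} with $\cO$
equal to $k$, to a polynomial subring $k[t]$ of $A$, and to a polynomial subring
$k[s,t]$ of $A$, respectively. The generic fibres have dimensions $d$, $d-1$ and
$d-2$.

An infinite finitely generated field is finite over $\QQ$, or over $k_0(t)$ with
$k_0$ finitely generated. Extend a $p$-adic valuation, or the $t$-adic one. The
residue field is finitely generated, hence unbounded.
\end{proof}

For polynomial rings the hypotheses on the field can be weakened.

\begin{theorem}\label{poly}
Let $k$ be a field, $n\geq2$ and $R=k[X_1,\ldots,X_n]$.
\begin{enumerate}[(a)]
\item If there are finite extensions $L\supset K\supset k$ with
$\Nm_{L/K}L^*\neq K^*$, then $\Sr(R)=n+1$. This applies to every infinite
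finitely generated field.
\item If $k$ is not algebraically closed, then $\Sr(R)\geq n$. If $k$ is finite,
or any proper subfield of $\overline{\FF}_p$, then $\Sr(R)=n$.
\item In all cases $\Sr(R)\geq n-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Break $L/K$ into a tower of simple extensions. The norm fails to be onto at
some step, so we may assume $L=K[T]/(f)$. Choose $a\in K^*$ which is not a norm,
and put $G=(F_n+a)(F_n+1)$. Let $G_0\in R$ be the norm of $G$ for the finite free
extension $R\subset K[X_1,\ldots,X_n]$. Then $G$ divides $G_0$, and
$G_0(0)=\Nm_{K/k}(a)\neq0$. So $(X_1,\ldots,X_n,G_0)$ is unimodular over $R$. If
it were reducible, then $(X_1,\ldots,X_n,G)$ would be reducible over
$K[X_1,\ldots,X_n]$, contrary to Corollary \ref{explicit}. An infinite finitely
generated field satisfies the hypothesis by Lemma \ref{norms}(a).

Parts (b) and (c) follow from Theorem \ref{affine}, except for (b) over a real
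closed field. There $-1$ is not a norm from $k(\sqrt{-1})$, and (a) applies.
\end{proof}

\begin{remark}\label{left}
For $k=\overline{\FF}_p$ we get only $n-1\leq\Sr(R)\leq n$, and for
$k=\overline{\QQ}$ only $n-1\leq\Sr(R)\leq n+1$. To improve the last upper bound
would require information of another kind. For example, if
$\Sr(\overline{\QQ}[X,Y])=2$, then every Mennicke symbol on an affine plane curve
over $\overline{\QQ}$ lifts to the plane, so $SK_1$ vanishes for all such curves.
As far as we know, this vanishing is open.
\end{remark}

\section{Stably free modules of every rank}

A unimodular row is \emph{completable} if it is the first row of an invertible
matrix. This happens exactly when its kernel, a stably free module, is free. As
in \cite{MK}, we detect non-completable rows on the complement in projective
space of a closed set defined by means of an iterated norm form. We work over a
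discrete valuation ring, which saves one dimension. We also use a form of highly
divisible degree, which removes the restriction to prime rank.

We first recall three standard facts.

\smallskip
\noindent{\bf (K1)} (See \cite{Kr}, \cite{So}.) For a ring $B$, the ring
$K_0(B)\oplus K_1(B)$, in which $K_1(B)$ has square zero, is a $\lambda$-ring.
For $\alpha\in\GL_n(B)$ one has
$\lambda^i(n,[\alpha])=(\binom ni,[\wedge^i\alpha])$. So for $y=[\alpha]$ and the
Adams operations $\psi^j$,
\[
\psi^jy=(-1)^{j-1}j\,\lambda^jy,\qquad
[\wedge^i\alpha]=\sum_{j=1}^i\binom{n}{i-j}\lambda^jy.
\]

\smallskip
\noindent{\bf (K2)} Let $X$ be a regular scheme, quasi-projective over a field or
a discrete valuation ring. Let $\iota:Y\to X$ be the inclusion of a regular
divisor with trivial normal bundle. The maps $\iota_*:K_1(Y)\to K_1(X)$ and
$\partial:K_1(X\setminus Y)\to K_0(Y)$ are $K_0(X)$-linear, and
\[
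\psi^j\iota_*=j\,\iota_*\psi^j,\qquad \partial\psi^j=j\,\psi^j\partial.
\]
This is the Riemann--Roch theorem without denominators (\cite{So}, Th\'eor\`eme
3). For the second formula one also uses that $\psi^j$ commutes with the boundary
map into $K_0$ of $X$ with supports in $Y$.

\smallskip
\noindent{\bf (K3)} (See \cite{Mi2} and \cite{We}.) A bounded exact complex $C$
of based free $B$-modules of finite rank has a torsion
$\tau(C)\in K_1(B)/[-1]$. If $\varphi:C\to C'$ is an isomorphism of complexes,
then $\tau(C)-\tau(C')=\pm\sum(-1)^i[\varphi_i]$. Suppose $B=\mathcal B[1/\pi]$
with $\mathcal B$ noetherian and $\pi$ not a zero divisor, and suppose $C$ comes
from a complex $\mathcal C$ of based free $\mathcal B$-modules. Then the boundary
map $K_1(B)\to G_0(\mathcal B/\pi)$ kills $[-1]$ and sends $\tau(C)$ to
$\pm\sum(-1)^i[H_i(\mathcal C)]$. Here $G_0$ is the Grothendieck group of coherent
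modules.

\begin{lemma}\label{k0}
Let $f$ be a monic irreducible polynomial of degree $M\geq2$ over a field
$\kappa$, and let $F=F_n$ be the attached form. Let $Z\subset\PP^n_\kappa$ be
given by $X_0=F(X_1,\ldots,X_n)=0$, and let $U=\PP^n_\kappa\setminus Z$. Then
\[
K_0(U)/M=(\ZZ/M)[h]/(h^{n+1}),\qquad h=1-[\mathcal O(-1)].
\]
\end{lemma}

\begin{proof}
We have $K_0(\PP^n_\kappa)=\ZZ[h]/(h^{n+1})$, and $K_0(U)$ is its quotient by the
image of $G_0(Z)$. We must show that this image lies in $MK_0(\PP^n_\kappa)$.

By induction on the dimension of supports, $G_0(Z)$ is generated by the direct
images of the structure sheaves of the normalizations $\widetilde W$ of the
integral closed subschemes $W\subset Z$. By Lemma \ref{aniso} the function field
of $W$ contains a root of $f$. So $\widetilde W$ is a scheme over
$\kappa'=\kappa[T]/(f)$, and the finite map $\widetilde W\to\PP^n_\kappa$ factors
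through $\PP^n_{\kappa'}$. The group $K_0(\PP^n_{\kappa'})$ is generated by the
classes $[\mathcal O(i)]$, whose direct images are $M[\mathcal O(i)]$.
\end{proof}

\begin{proposition}\label{noncomplete}
Let $n\geq3$, and let $M>n^2$ be a power of $2$. Let $V$ be a discrete valuation
ring with uniformizer $\pi$, fraction field $K$ and residue field $\kappa$. Let
$f\in V[T]$ be monic of degree $M$ and irreducible over $\kappa$, and let $F=F_n$
be the attached form. Let $g\in V[X_1,\ldots,X_n]$ have degree at most $1$, with
$g(0)\in V^*$. Assume that
\[
B=K[X_1,\ldots,X_n]/(F-\pi g)
\]
is regular. Then the unimodular row $x=(X_1,\ldots,X_n)$ over $B$ is not
completable.
\end{proposition}

\begin{proof}
Let $\mathcal B=V[X_1,\ldots,X_n]/(F-\pi g)$. It is flat over $V$, since
$F-\pi g$ is monic in $X_1$. Let $\mathcal U$ be the complement of
$\{X_0=F=0\}$ in $\PP^n_V$, with fibres $U_K$ and $U_\kappa$. The leading form of
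$F-\pi g$ is $F$. So $\Spec\mathcal B\subset\Aff^n_V$ is closed in $\mathcal U$.

\smallskip
\emph{Step 1: an invariant.} Using Lemma \ref{k0}, form the composite
\[
K_1(B)\xrightarrow{\ \iota_*\ }K_1(U_K)\xrightarrow{\ \partial\ }K_0(U_\kappa)
\longrightarrow(\ZZ/M)[h]/(h^{n+1}).
\]
The bundle $\mathcal O(1)$ is trivial on $\Spec B$. By linearity the image is
killed by $h$. So the composite has the form $y\mapsto\delta(y)h^n$, for a
homomorphism $\delta:K_1(B)\to\ZZ/M$.

We have $\psi^j(h^n)=(1-(1-h)^j)^n=j^nh^n$. By (K2),
\[
j\,\partial\iota_*\psi^jy=\partial\psi^j\iota_*y=j\,\psi^j\partial\iota_*y.
\]
Hence $j\,\delta(\psi^jy)=j^{n+1}\delta(y)$. By (K1) this reads
\[
j^2\bigl((-1)^{j-1}\delta(\lambda^jy)-j^{n-1}\delta(y)\bigr)=0
\quad\text{in }\ZZ/M.
\]
For $1\leq j\leq n$ we have $j^2\neq0$ in $\ZZ/M$. So the second factor is not a
unit, and therefore
\begin{equation}\label{parity}
\delta(\lambda^jy)\equiv j\,\delta(y)\pmod 2,\qquad 1\leq j\leq n.
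\end{equation}

\smallskip
\emph{Step 2: the invariant of the row.} Let $\tau$ be the torsion of the Koszul
complex of $x$ over $B$. The localization sequence is natural for the closed
immersion $\Spec\mathcal B\to\mathcal U$. So $\partial\iota_*$ is the boundary map
$K_1(B)\to G_0(\mathcal B/\pi)$ followed by the direct image to $K_0(U_\kappa)$.
In particular $\delta([-1])=0$, and $\delta(\tau)$ is defined.

The Koszul homology of $x$ on $\mathcal B$ is that of $(X_1,\ldots,X_n,F-\pi g)$
on $V[X_1,\ldots,X_n]$, hence that of $\pi g(0)$ on $V$. It consists of the
residue field $\kappa$ of the origin, in degree zero. A rational point of
$U_\kappa$ has class $h^n$. By (K3) we get $\delta(\tau)=\pm1$.

\smallskip
\emph{Step 3: the contradiction.} Suppose $x=e_1\alpha$ with
$\alpha\in\GL_n(B)$, and put $y=[\alpha]$. The maps $\wedge^i\alpha$ form an
isomorphism from the Koszul complex of $x$ to that of $e_1$, whose torsion is
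zero. By (K3) and (K1),
\[
\pm\tau=\sum_{i=1}^n(-1)^i[\wedge^i\alpha]
=\sum_{j=1}^n\ \sum_{i=j}^n(-1)^i\binom n{i-j}\lambda^jy
=(-1)^n\sum_{j=1}^n\binom{n-1}{j-1}\lambda^jy.
\]
By \eqref{parity}, and since $n\geq3$,
\[
\delta(\tau)\equiv\delta(y)\sum_{j=1}^n j\binom{n-1}{j-1}
=(n+1)2^{n-2}\,\delta(y)\equiv0\pmod2.
\]
This contradicts Step 2.
\end{proof}

\begin{theorem}\label{stablyfree}
Let $r\geq2$. In each of the following cases there is a smooth affine
$k$-algebra of dimension $d$ with a non-completable unimodular row of length
$r+1$, and so with a non-free stably free module of rank $r$.
\begin{enumerate}[(a)]
\item $d=r$, and $k$ is an infinite finitely generated field, a non-archimedean
local field, or $k_0(s,t)$ for any field $k_0$.
\item $d=r+1$, and $k$ is a finite field, or $k_0(s)$ for any field $k_0$.
\item $d=r+2$, and $k$ is any field.
\end{enumerate}
In {\rm(b)} and {\rm(c)} the algebra is a polynomial ring with one element
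inverted.
\end{theorem}

\begin{proof}
Put $n=r+1$, and let $M>n^2$ be a power of $2$. A finite field has an irreducible
polynomial of degree $M$. By Eisenstein's criterion, so does any field with a
discrete valuation.

(a) The field $k$ has a discrete valuation whose residue field is finite,
infinite and finitely generated, or $k_0(s)$. So there is a polynomial $f$ as in
Proposition \ref{noncomplete}, with $K=k$. Apply Bertini's theorem to the graph
of $F$ in $\Aff^{n+1}_k$. It shows that the hypersurface $F=l$ in $\Aff^n_k$ is
smooth for all $l$ in a dense open set of polynomials of degree at most one. The
polynomials $\pi g$, with $g$ of degree at most one over $V$ and $g\equiv1$
modulo $\pi$, are Zariski dense in this space. So we may choose $g$ with $B$
smooth. The algebra $B$ has dimension $r$, and Proposition \ref{noncomplete}
applies.

(b) Take $f\in k[T]$ irreducible of degree $M$. Let $V=k[t]_{(t)}$, $\pi=t$ and
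$g=1$. Then $B=k(t)[X_1,\ldots,X_n]/(F-t)$ is a localization of
$k[X_1,\ldots,X_n,1/F]$, and so it is regular. The row $(X_1,\ldots,X_n)$ is
unimodular over $k[X_1,\ldots,X_n,1/F]$. It is not completable there, since it is
not completable over $B$.

(c) Take $f=T^M-s$. The row $(X_1,\ldots,X_n)$ is unimodular over
$k[s,X_1,\ldots,X_n,1/F]$. By the proof of (b) it is not completable over the
localization $k(s)[X_1,\ldots,X_n,1/F]$.
\end{proof}

\begin{corollary}
Let $k$ be algebraically closed of characteristic zero, and let $r\geq2$. All
stably free modules of rank $r$ over all smooth affine $k$-algebras of dimension
$d$ are free if and only if $r\geq d-1$.
\end{corollary}

\begin{proof}
Freeness for $r>d$, $r=d$ and $r=d-1$ is proved in \cite{Ba}, \cite{Su2} and
\cite{FRS} respectively. If $r\leq d-2$, adjoin $d-r-2$ variables to the algebra
of Theorem \ref{stablyfree}(c). The module remains non-free, as one sees by
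setting these variables equal to zero.
\end{proof}

\begin{question}
Is $\Sr(\overline{\FF}_p[X_1,\ldots,X_n])=n-1$ for large $n$?
\end{question}

\begin{question}
Let $k$ be any field satisfying the hypothesis of Theorem \ref{poly}(a). Is
there, for some $d$, a non-free stably free module of rank $d$ over an affine
$k$-algebra of dimension $d$?
\end{question}

\end{document}
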